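# Square-root cancellation for Weyl sums on hypersurfaces and other thin sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Weyl sums of degree $d\ge4$ with bounded coefficients have square-root cancellation in $L^{d(d-1)}$ on every compact smooth hypersurface. The exponent is sharp. This settles the bounded-coefficient case of a conjecture of Demeter and Langowski in all remaining dimensions. The result follows from a mean value theorem valid on arbitrary subsets of the torus. That theorem also gives their conjecture on small cubes for bounded coefficients, Wooley's extended main conjecture for a family of boxes with any number of short sides, and the asymptotic formula for inhomogeneous Vinogradov systems at the critical exponent.

## 1. Introduction

Let $d\ge2$, $e(z)=e^{2\pi iz}$, and
$$s=\frac{d(d+1)}2,\qquad D=\frac{d(d-1)}2,\qquad P_x(t)=\sum_{j=1}^dx_jt^j,\qquad F(x)=\sum_{k=1}^Na_ke(P_x(k)).$$
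Vinogradov's mean value theorem [BDG, W1] states that $\int_{\mathbb T^d}|F|^{2s}\lesssim_\varepsilon N^\varepsilon\|a\|_2^{2s}$. We study means over thin subsets of $\mathbb T^d$.

### 1.1 Hypersurfaces and cubes

Let $\sigma$ be surface measure on a smooth hypersurface with nonvanishing Gaussian curvature. Demeter and Langowski [DL, Conjecture 1.1] conjectured that
$$\int|F|^q\,d\sigma\lesssim_\varepsilon N^\varepsilon\|a\|_2^q\qquad\text{for } q\le d(d-1).\tag{1.1}$$
They showed that this range cannot be enlarged, even for $a_k\equiv1$.

They also considered the *$\ell^p$ form* of such estimates, in which $\|a\|_2$ is replaced by $N^{1/2-1/p}\|a\|_p$. The two forms coincide when $|a_k|\equiv1$. The best previous ranges that we know are theirs:

| $d$ | proved in [DL] | conjectured |
|---|---|---|
| $2,3$ | full range | $q\le d(d-1)$ |
| $4$ | $q\le10$ | $q\le12$ |
| $5$ | $q\le18$, in $\ell^9$ form | $q\le20$ |
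| $\ge6$ | $q\le\frac{d^2-1}2$ ($d$ odd), $q\le\frac{d^2-4}2$ ($d$ even) | $q\le d(d-1)$ |

Earlier bounds for $q\ge d(d+1)$ are due to Chen and Shparlinski [CS].

**Theorem 1.** *Let $d\ge4$ and let $\sigma$ be surface measure on a compact $C^\infty$ hypersurface in $\mathbb T^d$, possibly with boundary. With $p=\frac{2(d-1)}{d-3}$,*
$$\int|F|^{d(d-1)}d\sigma\lesssim_{\sigma,\varepsilon}N^\varepsilon\big(N^{\frac12-\frac1p}\|a\|_p\big)^{d(d-1)}.$$
*In particular, if $|a_k|\le1$, then $\int|F|^qd\sigma\lesssim N^\varepsilon(N^{q/2}+N^{q-D})$ for all $q>0$.*

No curvature is assumed. We do not prove the $\ell^2$ form (1.1) for curved hypersurfaces. Demeter and Langowski asked whether curvature is needed for that form. It is, so Theorem 1 cannot hold with $p=2$.

**Proposition 2.** *For every $d\ge2$ there is a compact $C^\infty$ hypersurface on which (1.1) fails at $q=d(d-1)$.*

Their Conjecture 1.3 concerns small cubes. Its sharp exponent is $\rho_d=(3d^2-4)/4$ for even $d$ and $\rho_d=(3d^2-3)/4$ for odd $d$. They proved it for $d\le3$, in $\ell^6$ form for $d=4$, and in $\ell^9$ form for $d=5$.

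**Theorem 3.** *Let $d\ge5$, $q=\rho_d$ and $p=q/(q-s)$. For $0<\delta\le1$,*
$$\int_{[0,\delta]^d}|F|^q\lesssim_\varepsilon N^\varepsilon\delta^{\frac{d+1}2}\big(N^{\frac12-\frac1p}\|a\|_p\big)^q.$$

### 1.2 Wooley's extended main conjecture

Wooley [W3, Conjecture 8.1] conjectured that, for $a_k\equiv1$, $q\ge s+2$ and measurable $\Omega$,
$$\int_\Omega|F|^q\lesssim_\varepsilon N^\varepsilon\big(N^{q/2}|\Omega|+N^{q-s}\big).\tag{1.2}$$
For slabs $\mathbb T^{d-1}\times[0,\delta]$ this is the small cap problem of Demeter, Guth and Wang [DGW]. It was solved by Guth and Maldague [GM] for $d=3$, and recently by Jeong and Oh [JO] for $d\ge4$. For boxes with more short sides in degrees four and five, see [Bo, De, DL, Gl, FFGH].

**Theorem 4.** *Let $\Omega$ be a translate of $\prod_j[0,\delta_j]$, where $0<\delta_j\le1$, and $\delta_{j+1}\le\delta_j/N$ whenever $\delta_j<1$. Then (1.2) holds for all $q\ge s+1$ and all $|a_k|\le1$.*

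The case of one short side is the known slab estimate. The theorem also covers the boxes with short sides $N^{-1},\dots,N^{-m}$ that occur in the conditional Lemma 5.1 of [W3].

For $\mathbf h\in\mathbb Z^d$, let $J(N;\mathbf h)$ count the solutions of
$$\sum_{i=1}^s(k_i^j-l_i^j)=h_j\quad(1\le j\le d),\qquad 1\le k_i,l_i\le N.$$

**Theorem 5.** *Let $d\ge3$ and $(h_1,\dots,h_{d-1})\ne0$. There is $\eta=\eta(d)>0$ such that*
$$J(N;\mathbf h)=\mathfrak S(\mathbf h)\,\mathfrak J\,N^s+O_{\mathbf h}(N^{s-\eta}).$$

The singular series $\mathfrak S(\mathbf h)$ and singular integral $\mathfrak J$ are defined in Section 7. Wooley proved an asymptotic formula for $d=3$ in [W2]. For $d\ge4$ he obtained one with error $o(N^s)$, assuming (1.2) [W3, Theorem 1.4]. Our deduction needs only slabs, so it could also be based on [JO].

### 1.3 The general theorem

An *interval* is a set $I=[t_I,t_I+|I|)$ with integer endpoints. Define a norm on $\mathbb R^d$ and its unit ball by
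$$\|x\|_I=|I|\sup_{t\in I}|P_x'(t)|,\qquad \Pi_I=\{x:\|x\|_I<1\}.$$
Write $|\cdot|$ for Haar measure on $\mathbb T^d$. With $I_0=[1,N+1)$, put
$$\Lambda_q(\Omega)=\max_{I\subset I_0}|I|^{s-q/2}\,|\Omega+\Pi_I|.$$
Thus $\Lambda_q(\Omega)\lesssim1$ if, for each $I$, the set $\Omega$ can be covered by $O(|I|^{q/2})$ translates of $\Pi_I$.

**Theorem 6.** *Let $s+1\le q\le2s$ and $\frac1p+\frac sq=1$. For every Borel set $\Omega\subset\mathbb T^d$,*
$$\int_\Omega|F|^q\lesssim_{d,q,\varepsilon}N^\varepsilon\,\Lambda_q(\Omega)\,\|a\|_p^q.$$

At $q=2s$ this is Vinogradov's mean value theorem. The relation between $p$ and $q$ is the one in Drury's restriction theorem [Dr].

### 1.4 Method

One step of our argument resembles an idea of Bourgain and Demeter [BD]. A product of two exponential sums over a curve is a sum over a two-dimensional surface, and decoupling for that surface gives information below the natural scale of the curve. They use the surface $\gamma(t)+\gamma(t')$. We use the products $F_I\overline{F_I}$ of short sums, and hence the surface $\gamma(t)-\gamma(t')$, which near the diagonal is a cone. Lemma 9 is a $d$-linear analogue of their Jacobian and Plancherel estimate.

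We combine decoupling for this cone with the broad–narrow method [BG] and the high–low method [GMW]. The cone appears in high–low arguments in [GM] and [JO]. Lemma 7 is a weighted form of refined decoupling [GIOW], proved with the cone-to-cylinder device of Pramanik and Seeger [PS].

Two features of our argument matter. A concave truncation replaces the usual pruning of wave packets. Also, the induction runs over all sets at once, so it can pass from $\Omega$ to $\Omega+\Pi_I$.

The only deep input to Theorem 6 is decoupling in one dimension lower.

**Decoupling theorem** ([BDG]; see [GLYZ] for this formulation). *Let $\Gamma(z)=(z,\dots,z^{d-1})$, and partition $[0,1]$ into arcs $\theta$ of length $\delta$. If $f_\theta$ is a Schwartz function on $\mathbb R^{d-1}$ with spectrum within $\delta^{d-1}$ of $\Gamma(\theta)$, then*
$$\Big\|\sum_\theta f_\theta\Big\|_{2D}\lesssim_\varepsilon\delta^{-\varepsilon}\Big(\sum_\theta\|f_\theta\|_{2D}^2\Big)^{1/2}.$$

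## 2. Preliminaries

Write $F_I(x)=\sum_{k\in I}a_ke(P_x(k))$. For $y\in\mathbb Z$, define $\mathsf T_y\in SL_d(\mathbb Z)$ by
$$P_{\mathsf T_yx}(t)=P_x(t+y)-P_x(y).$$
This change of variables allows us to translate intervals.

The spaces $(\mathbb R^d,\|\cdot\|_I)$ are mutually isometric, and $\operatorname{vol}\Pi_I\asymp|I|^{-s}$. We have
$$\|x\|_I\asymp\max_{1\le j\le d}|I|^j|P_x^{(j)}(t_I)|,\qquad \|x\|_{I'}\le\frac{|I'|}{|I|}\|x\|_I\quad(I'\subset I).\tag{2.1}$$
Covering $C\Pi_I$ by translates of $\Pi_I$ gives
$$|\Omega+C\Pi_I|\lesssim_C|\Omega+\Pi_I|.\tag{2.2}$$

Let $\Pi_I^\circ=\{\xi:|\xi\cdot x|\le\|x\|_I\text{ for all }x\}$. Fix Schwartz functions $\phi_I\ge0$ with spectrum in $\Pi_I^\circ$, such that $\phi_I\ge1$ on $\Pi_I$ and $\phi_I(y)\lesssim_A(1+\|y\|_I)^{-A}$ for every $A$, uniformly in $I$.

Put $E=s+1$, and define
$$\omega_I(y)=c_d|I|^s(1+\|y\|_I)^{-E},\qquad\int\omega_I=1,\qquad g_I=|F_I|^2*\omega_I.$$
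Then
$$g_I(x+y)\le(1+\|y\|_I)^Eg_I(x),\qquad|F_I|^2\lesssim g_I.\tag{2.3}$$
For the second bound, note that $e(-P_x(t_I))F_I(x)$ has spectrum in $\Pi_I^\circ$, and use a reproducing kernel and Cauchy–Schwarz.

We also have
$$\omega_I*\omega_{I'}\lesssim\omega_{I'}\qquad(I'\subset I).\tag{2.4}$$
This is clear at points $z$ with $\|z\|_{I'}\le1$. For other $z$, split $\int\omega_I(y)\omega_{I'}(z-y)\,dy$ into two parts. If $\|y\|_{I'}\le\|z\|_{I'}/2$, then $\omega_{I'}(z-y)\lesssim\omega_{I'}(z)$. Otherwise (2.1) and $E\ge s$ give $\omega_I(y)\lesssim\omega_{I'}(z)$.

**Scales.** Fix a large integer $m$. Let $N=2^n$ be large in terms of $d$ and $m$, and put
$$B=N^{1/m},\qquad M_j=2^{\lfloor jn/m\rfloor}\quad(0\le j\le m).$$
Then $B/2\le M_j/M_{j-1}\le2B$. Let $\mathcal I_j$ be the partition of $I_0$ into intervals of length $M_j$. The *children* of $I\in\mathcal I_j$ are the members of $\mathcal I_{j-1}$ inside it.

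We write $X\lessapprox Y$ for $X\le C(d,m)B^{C(d)}Y$. The exponent of $B$ does not depend on $m$.

Given a threshold $T>0$, define the truncated square functions
$$v_I=\min(g_I,T),\qquad G_j=\sum_{I\in\mathcal I_j}v_I.$$
The first inequality in (2.3) also holds for $v_I$.

## 3. Three lemmas

**Lemma 7 (decoupling for the difference surface).** *Fix $j$, and put $M=M_j$ and $R=B^{d+1}$. For $I$ in a subfamily of $\mathcal I_j$, let $h_I$ be a trigonometric polynomial with spectrum in $\Pi_I^\circ\cap\{|\xi_1|\ge M/B\}$. Let $U_I>0$ be periodic, with*
$$|h_I|\le U_I,\qquad U_I(x+y)\le(1+\|y\|_I/R)^{2E}U_I(x).$$
*Then*
$$\int_{\mathbb T^d}\Big|\sum_Ih_I\Big|^{2D}\Big(\sum_IU_I\Big)^{1-D}\lessapprox\sum_I\int_{\mathbb T^d}U_I^{D+1}.$$

*Proof.* Since $\|e_1\|_I=M$, all frequencies satisfy $|\xi_1|\le M$. Split them into $O(R)$ classes by a smooth partition of unity in $\xi_1$ at scale $M/R$. Each piece of $h_I$ is a convolution along $e_1$ at scale $R/M$, so it is $O(U_I)$. We may therefore assume that all frequencies satisfy $|\xi_1-\eta|\le M/R$, for a single $\eta$ with $|\eta|\ge M/(2B)$.

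For $J\in\mathcal I_l$ with $l\ge j$, let $h_J$ and $U_J$ be the sums over $I\subset J$, and set
$$\mathcal E_J=\int|h_J|^{2D}U_J^{1-D}.$$
Intervals containing no $I$ from the subfamily are omitted. For nonnegative numbers $X_{J'}$ indexed by the children of $J$, Hölder's inequality gives
$$\Big(\sum_{J'}X_{J'}^{1/D}\Big)^DU_J^{1-D}\le\sum_{J'}X_{J'}U_{J'}^{1-D}.\tag{3.1}$$
With Cauchy–Schwarz, this yields $\mathcal E_J\le(2B)^D\sum_{J'}\mathcal E_{J'}$. We use this bound for $j<l\le j+d+1$.

For larger $l$ we have $|J|\ge RM$, and we claim that
$$\mathcal E_J\lesssim_mB^{1/m}\sum_{J'}\mathcal E_{J'}.\tag{3.2}$$
Put $z(t)=(t-t_J)/|J|$. Define a linear map $\Theta:\mathbb R^{d-1}\to\mathbb R^d$ by
$$P'_{\Theta y}(t)=\eta^{-1}\,y\cdot\Gamma(z(t)).$$
For $I\subset J$ in $\mathcal I_j$, write $z_I=z(t_I)$. Then
$$\|\Theta y\|_I\lesssim B|y|,\qquad\big\|\Theta y-\eta^{-1}(y\cdot\Gamma(z_I))e_1\big\|_I\lesssim B|y|\frac M{|J|}\le B^{-d}|y|.$$
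Since $\xi_1/\eta=1+O(B^{-d})$, each frequency $\xi$ of $h_I$ satisfies
$$\xi\cdot\Theta y=y\cdot\Gamma(z_I)+O(B^{-d}|y|).$$

Fix a nonzero Schwartz function $\chi$ on $\mathbb R^{d-1}$ with spectrum in the unit ball. For each $x$, the function $y\mapsto h_{J'}(x+\Theta y)\chi(B^{-d}y)$ has spectrum within $O(B^{-d})$ of $\Gamma(z(J'))$. The arcs $z(J')$ have length $\asymp B^{-1}$, so the decoupling theorem applies. Put
$$X_J(x)=\int|h_J(x+\Theta y)\chi(B^{-d}y)|^{2D}dy,$$
and define $X_{J'}$ in the same way, with the same $\Theta$. Decoupling and (3.1) give
$$X_JU_J^{1-D}\lesssim_mB^{1/m}\sum_{J'}X_{J'}U_{J'}^{1-D}.$$
The ratio $U_J(x+\Theta y)/U_J(x)$ and its reciprocal are $O((1+B^{-d}|y|)^{2E})$. Hence
$$\int X_JU_J^{1-D}dx\asymp B^{d(d-1)}\mathcal E_J,$$
and likewise for each $J'$. This proves (3.2).

Iterate from $I_0$ down to level $j$. There are at most $m$ uses of (3.2) and at most $d+1$ uses of the trivial bound. Finally, $\mathcal E_I\lesssim\int U_I^{D+1}$. ∎

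**Lemma 8 (growth of the truncated square function).** *There is $C_0=C_0(d)\ge1$ such that, for $1\le j\le m$, $T>0$ and open $X\subset\mathbb T^d$,*
$$\int_{X\cap\{G_j\ge C_0G_{j-1}\}}G_j^{D+1}\lessapprox\sum_{I\in\mathcal I_j}\int_{X+\Pi_I}v_I^{D+1}.$$

*Proof.* Assume $X\neq\emptyset$, put $M=M_j$, and omit the intervals with $F_I\equiv0$. Set
$$f_I=v_I1_{X+\Pi_I},\qquad u_I=f_I*(M^s\phi_I).$$
By (2.3), $u_I\lesssim v_I$ everywhere, and $u_I\gtrsim v_I$ on $X$.

Choose a Schwartz function $\psi$ on $\mathbb R$ with $\widehat\psi=1$ on $[-1,1]$. Define
$$\ell_I(x)=\int u_I(x-\tau e_1)\,\frac MB\,\psi\Big(\frac{M\tau}B\Big)d\tau,\qquad h_I=u_I-\ell_I.$$
Then $h_I$ has the spectrum required in Lemma 7.

We first bound $\ell_I$. Let $w(\tau)=\frac MB(1+M|\tau|/B)^{-E-2}$. As $I'$ runs over the children of $I$, the functions $\tau\mapsto F_{I'}(x-\tau e_1)$ have spectra in disjoint intervals of length $\asymp M/B$. Local $L^2$ orthogonality and (2.3) give
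$$\int|F_I(x-\tau e_1)|^2w\,d\tau\lesssim\sum_{I'}\int|F_{I'}(x-\tau e_1)|^2w\,d\tau\lesssim\sum_{I'}g_{I'}(x).$$
Convolve with $\omega_I$, and use (2.4) and $u_I\lesssim g_I$. This gives $|\ell_I|\lesssim\sum_{I'}g_{I'}$. Also $|\ell_I|\lesssim T$. Since truncation is subadditive,
$$|\ell_I|\lesssim\min\Big(T,\sum_{I'}g_{I'}\Big)\le\sum_{I'}v_{I'}.$$
All these constants depend only on $d$. For large $C_0$ it follows that
$$G_j\lesssim\Big|\sum_Ih_I\Big|\qquad\text{on }X\cap\{G_j\ge C_0G_{j-1}\}.\tag{3.3}$$

Now put $U_I=C\,f_I*\big[M^s(1+\|\cdot\|_I/R)^{-2E}\big]$. For large $C=C(d)$, these functions satisfy the hypotheses of Lemma 7. By (2.3) and Young's inequality,
$$U_I\lessapprox v_I,\qquad\|U_I\|_{D+1}\lessapprox\|f_I\|_{D+1}.$$
On the set in (3.3) we therefore have
$$G_j^{D+1}\lessapprox\Big|\sum_I h_I\Big|^{2D}\Big(\sum_I U_I\Big)^{1-D}.$$
Lemma 7 completes the proof. ∎

**Lemma 9 (transversality).** *Let $J_1,\dots,J_d\in\mathcal I_{m-1}$ be distinct and pairwise nonadjacent. Let $i\le m-1$, $K=N/M_i$ and $\mathcal L\subset\mathcal I_i$. Put $F_J^{\mathcal L}=\sum_{I\in\mathcal L,\,I\subset J}F_I$. For every $x_0$,*
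$$\int_{K\Pi_{I_0}}\prod_{\nu=1}^d|F^{\mathcal L}_{J_\nu}(x_0+y)|^2dy\lessapprox\operatorname{vol}(K\Pi_{I_0})\Big(\sum_{I\in\mathcal L}g_I(x_0)\Big)^d.$$

*Proof.* Take $I_\nu\subset J_\nu$ in $\mathcal L$, and put $z_\nu=t_{I_\nu}/N$. In the frequency coordinates $\xi_l/N^l$, the function
$$\phi_{I_0}(y/K)\prod_\nu F_{I_\nu}(x_0+y)$$
has spectrum in a ball of radius $O(1/K)$ about $\big(\sum_\nu z_\nu^l\big)_{l\le d}$.

Suppose the balls for two tuples $(z_\nu)$ and $(z'_\nu)$ meet. By Newton's identities, the polynomial $\prod_\nu(z-z_\nu)-\prod_\nu(z-z'_\nu)$ has coefficients $O(1/K)$. Evaluate it at $z_\nu$. Since $|z_\nu-z'_\mu|\ge1/(2B)$ for $\mu\ne\nu$, we get $|z_\nu-z'_\nu|\lesssim B^{d-1}/K$.

So the balls have overlap $\lessapprox1$. Now apply Plancherel's theorem, followed by the bound
$$|F_I(x_0+y)|^2\lesssim(1+\|y\|_{I_0}/K)^Eg_I(x_0),$$
which follows from (2.1) and (2.3). ∎

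## 4. Proof of Theorem 6

**Proposition 10.** *Let $H=\|a\|_2^2>0$ and $L\ge B^5$. Put $\lambda=(LH)^{1/2}$ and $T=B^6H/L$. Let*
$$V=\Big\{x\in\Omega:\ |F(x)|\ge\lambda,\ \max_{J\in\mathcal I_{m-1}}|F_J(x)|\le\frac\lambda{8d}\Big\}.$$
*Then*
$$|V|\lessapprox L^{-s-1}\sum_{\substack{1\le j<m\\M_j\le B^6N/L}}\ \sum_{I\in\mathcal I_j}\int_{\Omega+2\Pi_I}\min(g_I/T,1)^{D+1}.$$

*Proof.* **Step 1: transverse intervals.** Let $x\in V$. The intervals $J\in\mathcal I_{m-1}$ with $|F_J(x)|<\lambda/(4B)$ contribute at most $\lambda/2$ to $|F(x)|$. At least $4d$ other intervals remain. So there are pairwise nonadjacent $J_1,\dots,J_d$ with
$$|F_{J_\nu}(x)|\ge\lambda/(4B).\tag{4.1}$$

**Step 2: heavy intervals are negligible.** Put $C_1=4^EC_0$. Call $I$ *heavy at $x_0$* if $g_I(x_0)>T$, and *light* otherwise. Suppose that $G_l(x_0)\le C_1^lH$ for all $l\le i$, and let $x\in x_0+(N/M_i)\Pi_{I_0}$.

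Let $S_l$ be the sum of $|F_I(x)|$ over the $I\in\mathcal I_l$ that are heavy at $x_0$. We claim that
$$S_i\le\lambda/(16B).\tag{4.2}$$
At level $0$ we have $g_I=|a_k|^2$, so $S_0\le H/\sqrt T$. At each level $l\le i$ there are $O_m(H/T)$ heavy intervals. Each has at most $2B$ children. By (2.1) and (2.3), a light child satisfies $|F_{I'}(x)|\lesssim\sqrt T$. Hence
$$S_l\le S_{l-1}+O_m(BH/\sqrt T).$$
Since $BH/\sqrt T=\lambda/B^2$ and $B$ is large, (4.2) follows.

**Step 3: stopping time.** We have $G_0\le H$. For each $x\in V$ there is a least $j\in[1,m-1]$ with $G_j(x)>C_1^jH$.

Suppose not. Then (4.2), with $x_0=x$ and $i=m-1$, shows that $J_1$ is light. So $|F_{J_1}(x)|\lesssim\sqrt T\le\lambda/B^2$, which contradicts (4.1).

Let $V_j$ be the set of points with stopping level $j$. Since $G_j\le TN/M_j$, this set is empty unless $M_j\le B^6N/L$.

**Step 4: local density.** Put $\Delta=(N/M_j)\Pi_{I_0}$ and fix $x_0\in V_j$. Let $\mathcal L$ be the family of intervals in $\mathcal I_{j-1}$ that are light at $x_0$. Then
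$$\sum_{I\in\mathcal L}g_I(x_0)\le G_{j-1}(x_0)\lesssim_mH.$$
Note that $2\Delta\subset(N/M_{j-1})\Pi_{I_0}$. By (4.1) and (4.2), each $x\in V\cap(x_0+2\Delta)$ satisfies
$$\prod_\nu|F^{\mathcal L}_{J_\nu}(x)|^2\ge\Big(\frac\lambda{8B}\Big)^{2d}$$
for one of at most $(2B)^d$ tuples $(J_\nu)$. Lemma 9 with $i=j-1$ gives
$$\operatorname{vol}\{y\in2\Delta:x_0+y\in V\}\lessapprox L^{-d}\operatorname{vol}\Delta.$$
By Fubini's theorem,
$$|V_j|\operatorname{vol}\Delta=\int_{\mathbb T^d}\operatorname{vol}\{y\in\Delta:z+y\in V_j\}\,dz.$$
The integrand vanishes unless $z\in x_0+\Delta$ for some $x_0\in V_j$. Therefore
$$|V_j|\lessapprox L^{-d}\,|V_j+\Delta|.$$

**Step 5: the enlarged set.** On the open set $X=V_j+\Delta$, (2.3) gives
$$G_j\ge2^{-E}C_1^jH,\qquad G_{j-1}\le2^EC_1^{j-1}H.$$
Thus $G_j\ge C_0G_{j-1}$ and $G_j\ge H$ there. Also $X+\Pi_I\subset\Omega+2\Pi_I$ for $I\in\mathcal I_j$. Lemma 8 yields
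$$|X|\lessapprox(T/H)^{D+1}\sum_{I\in\mathcal I_j}\int_{\Omega+2\Pi_I}\min(g_I/T,1)^{D+1}.$$
Since $T/H=B^6/L$ and $d+D=s$, the proposition follows. ∎

### The induction

For $N$ a power of two, let $A(N)$ be the least constant such that
$$\int_\Omega|F|^q\le A(N)\Lambda_q(\Omega)H^{q-s}\tag{4.3}$$
holds for all $\Omega$ and all $a$ with $|a_k|\in\{0,1\}$. Here $H=\sum_k|a_k|$. By translation, the same constant works on any interval of length $N$.

Put $\alpha=q/2$ and $\Lambda=\Lambda_q(\Omega)$. Since $|\Omega|\le\Lambda N^{\alpha-s}$, we have $A(N)\le N^\alpha$. Fix $0<\varepsilon<1$ and put $\delta=\varepsilon/q$. Take $m\ge5/\delta$. We split $\Omega$ into three parts.

*Small values.* The part where $|F|^2\le N^\delta H$ contributes at most
$$N^{\varepsilon/2}H^\alpha\Lambda N^{\alpha-s}\le N^{\varepsilon/2}\Lambda H^{q-s},$$
because $H\le N$ and $\alpha\le s$.

*Narrow points.* The part where $|F|\le16d\max_{J\in\mathcal I_{m-1}}|F_J|$ contributes at most
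$$(16d)^qA(M_{m-1})\Lambda H^{q-s}.$$
Here we apply (4.3) on each $J$ and use $q-s\ge1$.

*Broad points.* The rest is covered by $O(\log N)$ sets $V\cap\{|F|<2\lambda\}$, with $V$ as in Proposition 10 and $L\ge N^\delta$. Put
$$r=s+1-\alpha.$$
Since $d\le(s+1)/2\le\alpha\le s$, we have
$$1\le r\le\min(\alpha,D+1),\qquad(q-s)r\ge\alpha.\tag{4.4}$$
For the last inequality, the function $(2\alpha-s)(s+1-\alpha)-\alpha$ is concave and vanishes at $\alpha=(s+1)/2$ and $\alpha=s$.

Let $|I|=M$ and $H_I=\sum_{k\in I}|a_k|$. By (2.2), $|\Omega+2\Pi_I|\lesssim\Lambda M^{\alpha-s}$. For $I'\subset I$ we have
$$\Omega+2\Pi_I+\Pi_{I'}\subset\Omega+3\Pi_{I'}.$$
So every translate of $\Omega+2\Pi_I$ has $\Lambda_q\lesssim\Lambda$ relative to $I$. Jensen's inequality and (4.3) give
$$\int_{\Omega+2\Pi_I}g_I^\alpha\lesssim A(M)\Lambda H_I^{q-s}.$$
Interpolate with the volume bound by Hölder's inequality. Using $\alpha-s+r=1$, $H_I\le M$ and (4.4), we obtain
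$$\int_{\Omega+2\Pi_I}g_I^r\lesssim(1+A(M))\,\Lambda M^{\alpha-s+r}\Big(\frac{H_I}M\Big)^{(q-s)r/\alpha}\le(1+A(M))\,\Lambda H_I.$$

Let $A^*$ be the maximum of $1+A(M)$ over powers of two $M\le B^6N^{1-\delta}$. Since $\min(g_I/T,1)^{D+1}\le(g_I/T)^r$, Proposition 10 gives
$$\lambda^q|V|\lessapprox(LH)^\alpha L^{-s-1}(L/H)^rA^*\Lambda H=A^*\Lambda H^{q-s}.$$

Altogether, for some $C=C(d)$,
$$A(N)\le N^{\varepsilon/2}+(16d)^qA(M_{m-1})+C_mB^C(\log N)A^*.$$
Fix $m$ so large that also $(C+6)/m\le\varepsilon\delta/2$. Suppose that $A(M)\le C_*M^\varepsilon$ for all powers of two $M<N$, where $C_*\ge1$. Then
$$A(N)\le C_*N^\varepsilon\big(N^{-\varepsilon/2}+2(16d)^qB^{-\varepsilon}+2C_mN^{-\varepsilon\delta/2}\log N\big).$$
The bracket is at most $1$ for large $N$, independently of $C_*$. By induction, $A(N)\lesssim_\varepsilon N^\varepsilon$.

For general $N$, split $I_0$ into $O(\log N)$ intervals whose lengths are powers of two.

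For general $a$, normalise $\|a\|_p=1$ and split according to $2^{-i-1}<|a_k|\le2^{-i}$. The $i$th piece has at most $\min(2^{(i+1)p},N)$ terms. It is the average of two sequences of modulus $2^{-i}$ on the same support. Since $q-s=q/p$, its sum has $L^q(\Omega)$ norm
$$\lesssim(N^\varepsilon\Lambda)^{1/q}\min(1,2^{-i}N^{1/p}).$$
Summing over $i$ proves Theorem 6. ∎

## 5. Hypersurfaces

Let $\mathcal C=\prod_j(-N^{-j},N^{-j})$ and $F^\sharp(x)=\sup_{y\in\mathcal C}|F(x+y)|$. By (2.1) and Taylor expansion, there is $C=C(d)$ with
$$C^{-1}\mathcal C\subset\Pi_I\subset C(N/|I|)^d\,\mathcal C\qquad(I\subset I_0).\tag{5.1}$$

**Corollary 11.** *Let $p,q$ be as in Theorem 6. Let $\mu$ be a measure carried by $S\subset\mathbb T^d$, with $\mu(x+\mathcal C)\le wN^{-s}$ for all $x$. Then*
$$\int(F^\sharp)^qd\mu\lesssim N^\varepsilon w\,\Lambda_q(S)\|a\|_p^q.$$

*Proof.* By (2.3), $F^\sharp(x)^2\lesssim g_{I_0}(x+y)$ for all $y\in\mathcal C$. Average over $y$, and use Fubini's theorem and Jensen's inequality:
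$$\int(F^\sharp)^qd\mu\lesssim w\int_{S+\mathcal C}g_{I_0}^{q/2}\le w\sup_z\int_{S+\mathcal C+z}|F|^q.$$
By (5.1) and (2.2), $\Lambda_q(S+\mathcal C+z)\lesssim\Lambda_q(S)$. Apply Theorem 6. ∎

We need Yomdin's quantitative Sard theorem for polynomials [Y].

**Yomdin's theorem.** *If $\varphi$ is a real polynomial of degree at most $n$ on $\mathbb R^k$ and $\gamma>0$, then $\varphi(\{x\in[0,1]^k:|\nabla\varphi(x)|\le\gamma\})$ can be covered by $C(k,n)$ intervals of length $\gamma$.*

### Proof of Theorem 1

Take $q=2D$. For $d\ge4$ we have $s+1\le q\le2s$. Also $s-q/2=d=q(\frac12-\frac1p)$. So we must prove that
$$\int|F|^qd\sigma\lesssim N^{d+\varepsilon}\|a\|_p^q.$$

Cover the hypersurface by finitely many smooth graphs $x_l=\psi(x')$, where $x'=(x_i)_{i\ne l}$. Fix a small $\eta>0$, and cut each domain into $O(N^{(d-1)\eta})$ cubes $Q$ of side at most $N^{-\eta}$.

On each $Q$, a Taylor polynomial $\varphi$ of degree $O(d/\eta)$ approximates $\psi$ to within $o(N^{-d})$. Both $\varphi$ and $\nabla\varphi$ are bounded on $Q$. It suffices to bound the integral of $(F^\sharp)^q$ over the graph of $\varphi$. Constants may now depend on $\eta$.

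Define
$$\tau(x')=\max\Big(N^{-l},\ \max_{i\ne l}N^{-i}|\partial_i\varphi(x')|\Big).$$
Split $Q$ into $O(\log N)$ sets $Q_\tau=\{\tau\le\tau(x')<2\tau\}$. Let $S_\tau\subset\mathbb T^d$ be the graph over $Q_\tau$, and let $\mu_\tau$ be the image of $dx'$ on it.

**Density.** We claim that
$$\mu_\tau(x+\mathcal C)\lesssim\tau^{-1}N^{-s}.\tag{5.2}$$
The points with $\tau(x')=N^{-l}$ contribute $O(N^{l-s})$, and they occur only if $\tau\le N^{-l}$.

Every other point has $|\partial_i\varphi|\ge\tau N^i$ for some $i\ne l$. On a line parallel to $e_i$, the polynomial $\varphi$ has boundedly many intervals of monotonicity. So the set where $|\partial_i\varphi|\ge\tau N^i$, and $\varphi$ is within $N^{-l}$ of a given value modulo $1$, has length $O(\tau^{-1}N^{-l-i})$. Integrating over the remaining coordinates proves (5.2).

**Neighbourhoods.** We claim that
$$|S_\tau+\rho\,\mathcal C|\lesssim\rho\tau\qquad(\rho\ge1).\tag{5.3}$$
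Put $b_i=\min(1,\rho N^{-i})$. Cover $Q$ by $O(\prod_{i\ne l}b_i^{-1})$ boxes with sides $b_i$.

Rescale one such box to the unit cube. At points of $Q_\tau$, the gradient of the rescaled polynomial is $O(\rho\tau)$. By Yomdin's theorem, the values of $\varphi$ at these points lie in $O(1)$ intervals of length $\rho\tau$.

Since $\rho N^{-l}\le2\rho\tau$, the part of $S_\tau$ over this box, thickened by $\rho\,\mathcal C$, has measure $O(\rho\tau\prod_{i\ne l}b_i)$ in the torus. Summing over the boxes proves (5.3).

By (5.1) and (5.3),
$$\Lambda_q(S_\tau)\lesssim\max_I|I|^d(N/|I|)^d\tau=N^d\tau.$$
Corollary 11, with $w\asymp\tau^{-1}$, now gives
$$\int(F^\sharp)^qd\mu_\tau\lesssim N^{d+\varepsilon}\|a\|_p^q.$$
Sum over $\tau$ and $Q$, and take $\eta$ small. The final assertion of the theorem follows from Hölder's inequality and $|F|\le N$. ∎

### Proof of Proposition 2

For $n\ge1$, put $K=2^{n^2}$, $t=K^{2d}$ and $M=t/K$. The hyperplane $\{y:P_y'(t)=0\}$ is the graph $y_d=\ell_n(y')$ of a linear form with coefficients $O(1/t)$.

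Let $z_n=(2^{-n},0,\dots,0)\in\mathbb R^{d-1}$. Let $\chi$ be smooth, supported in $|y'|\le1/4$, and equal to $1$ on $|y'|\le1/8$. Set
$$\psi(x')=\sum_n\chi\big(2^n(x'-z_n)\big)\,\ell_n(x'-z_n).$$
The supports are disjoint, and the series converges in every $C^k$ norm. Let $\sigma$ be surface measure on the graph of $\psi$ over a small ball about $0$.

Consider the set
$$\Sigma=\{y:P_y'(t)=0,\ |P_y^{(j)}(t)|\le cM^{-j}\text{ for }2\le j\le d\}.$$
Its diameter is $O(K^d/t)=O(t^{-1/2})$. So $(z_n,0)+\Sigma$ lies on the graph for large $n$. The Taylor coefficients at $t$ are unimodular coordinates, and $|\nabla_yP_y'(t)|\ge t^{d-1}$. Hence $\Sigma$ has area $\gtrsim t^{d-1}M^{1-s}$.

Take $N=2t$ and $a_k=e(-P_{(z_n,0)}(k))1_{[t,t+M)}(k)$. If $c$ is small, then $|F|\gtrsim M$ on $(z_n,0)+\Sigma$. Therefore
$$\int|F|^{2D}d\sigma\gtrsim t^{d-1}M^{2D+1-s}=K^{d-1}\|a\|_2^{2D}.$$
Since $K\asymp N^{1/(2d)}$, (1.1) fails. ∎

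## 6. Boxes and cubes

### Proof of Theorem 4

If $x\in\prod_i[0,\delta_i]$ and $\delta_j<1$, the hypothesis gives $|P_x^{(j)}(t)|\lesssim\delta_j$ for $0\le t\le N$. Apply the automorphism $\mathsf T_{t_I}$ and (2.1) to get
$$|\Omega+\Pi_I|\lesssim\prod_j\max(\delta_j,M^{-j}),\qquad M=|I|.\tag{6.1}$$
The logarithm of the right side is convex in $\log M$. So it suffices to examine $M=1$ and $M=N$, and we obtain
$$\Lambda_q(\Omega)\lesssim1+N^{s-q/2}W,\qquad W=\prod_j\max(\delta_j,N^{-j}).$$
Lebesgue measure on $\Omega$ satisfies the hypothesis of Corollary 11 with $w\asymp|\Omega|/W\le1$. Since $\|a\|_p^q\le N^{q-s}$, this proves (1.2) for $s+1\le q\le2s$. For larger $q$, use $|F|\le N$. ∎

### Proof of Theorem 3

Write $\delta=N^{-u}$, $\Omega=[0,\delta]^d$ and $n=d+1$. Put
$$c=s-\frac q2=\frac12\Big\lfloor\frac{(d+2)^2}4\Big\rfloor\ge\frac{n(n+2)}8.$$
The desired bound is $N^{c-un/2+\varepsilon}\|a\|_p^q$. For $u\ge d$ it follows from $|F|^q\le N^s\|a\|_p^q$ and $q\le2D$. Assume that $u\le d$.

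Corollary 11 applies with $w\asymp N^{-\vartheta}$, where $\vartheta=\sum_{j=1}^d(u-j)_+$. So it suffices to show, for $|I|=N^{1-\kappa}$ with $0\le\kappa\le1$, that
$$N^{-\vartheta-c\kappa}|\Omega+\Pi_I|\lesssim N^{-un/2}.\tag{6.2}$$

Put $\kappa_0=u(n-2u)_+/(2c)$. Then $\kappa_0\le1/2$. Also $\kappa_0\le1-u/d$. This is clear unless $d/2<u<n/2$, and in that range $\kappa_0\le2/(d+3)\le(d-1)/(2d)$.

**Case $\kappa\ge\kappa_0$.** The cube lies in the box with sides $N^{-(u-d+j)_+}$, to which (6.1) applies. Thus (6.2) holds whenever
$$f(\kappa):=\vartheta+c\kappa-\frac{un}2+\sum_{j=1}^d\min\big((u-d+j)_+,\,j(1-\kappa)\big)\ge0.$$
The function $f$ is concave, so we check the endpoints.

As a function of $u$, the value $f(1)$ is linear between consecutive integers. At integers it equals $c-u(d+2-u)/2\ge0$.

At $\kappa_0\le1-u/d$, the sum equals $\vartheta+u$. Since $2\vartheta+u\ge u^2$, we get
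$$f(\kappa_0)\ge c\kappa_0-u(n-2u)/2\ge0.$$

**Case $\kappa<\kappa_0$.** Now $0<u<n/2$. In the coordinates $N^ix_i$, the cube has sides at most $N^{(i-u)_+}$. In the same coordinates, $\Pi_I$ lies in a parallelepiped with edge lengths $O(N^{\kappa j})$, $1\le j\le d$.

The volume of a sum of segments is the sum of the absolute determinants of its $d$-element subfamilies. By Hadamard's inequality,
$$|\Omega+\Pi_I|\lesssim N^{-s}\prod_{i=1}^d\max\big(N^{(i-u)_+},N^{\kappa(n-i)}\big)=N^{\vartheta-du+Z(\kappa)},$$
where
$$Z(\kappa)=\sum_{i=1}^d\big(\kappa(n-i)-(i-u)_+\big)_+.$$
We need $Z(\kappa)-c\kappa\le u(d-1)/2$. The left side is convex and vanishes at $0$. So it suffices to prove that $Z(\kappa_0)\le u(d-u)$.

The summand decreases in $i$. Comparison with an integral gives
$$Z(\kappa_0)\le\kappa_0\Big(nu-\frac{u^2}2\Big)+\frac{\kappa_0^2(n-u)^2}{2(1+\kappa_0)}.$$
Put $y=u/n$. We use three inequalities:
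$$\kappa_0\le\frac n{n+2}\,4y(1-2y),\qquad\frac{\kappa_0}{1+\kappa_0}\le\frac13,\qquad(1-2y)\Big(1-\frac y2\Big)\le(1-y)\Big(1-\frac{3y}2\Big).$$
They give
$$\frac{Z(\kappa_0)}{u(n-u)}\le\frac n{n+2}\Big(4y-6y^2+\frac23(1-2y)(1-y)\Big)\le\frac n{n+2}\cdot\frac{37}{42}.$$
For $n\ge6$ this is at most $1-\frac2n\le\frac{d-u}{n-u}$, as required. ∎

## 7. Proof of Theorem 5

Take $a_k\equiv1$, so that $J(N;\mathbf h)=\int|F|^{2s}e(-\mathbf h\cdot x)\,dx$. For a rational point $b/n\in\mathbb T^d$ in lowest terms, and for $y\in\mathbb R^d$, put
$$S(b/n)=\frac1n\sum_{k=1}^ne(P_b(k)/n),\qquad\mathcal V(y)=\int_0^1e(P_y(t))\,dt,$$
$$\mathfrak S(\mathbf h)=\sum_{b/n}|S(b/n)|^{2s}e(-\mathbf h\cdot b/n),\qquad\mathfrak J=\int_{\mathbb R^d}|\mathcal V|^{2s}.$$
We use three standard facts.

**(a)** [GT, Proposition 4.3] If $|\sum_{k\le Y}e(P_x(k))|\ge\delta Y$ with $0<\delta<1/2$, then some positive integer $n\lesssim\delta^{-C}$ satisfies $\operatorname{dist}(nx_j,\mathbb Z)\lesssim\delta^{-C}Y^{-j}$ for all $j$. Here $C=C(d)$.

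**(b)** [V, Chapter 7] With $y_j=N^j(x_j-b_j/n)$,
$$F(x)=NS(b/n)\mathcal V(y)+O(n(1+|y|)).$$
Also $|S(b/n)|\lesssim n^{\varepsilon-1/d}$ and $|\mathcal V(y)|\lesssim(1+|y|)^{-1/d}$.

**(c)** [ACK, Chapters 1–2] Both $\sum_{b/n}|S(b/n)|^{2k}$ and $\int|\mathcal V|^{2k}$ converge for integers $k$ with $2k>s+2$. For $d\ge3$ this includes $k=s-1$.

**Major arcs.** Fix a small $\beta=\beta(d)>0$, and put
$$\lambda=N^{1-\beta},\qquad Q=N^{2C\beta},\qquad\Phi=\min(|F|,\lambda)^{2s}.$$
Let $\mathfrak M$ be the union of the disjoint boxes $|x_j-b_j/n|\le QN^{-j}$ with $n\le Q$. It has measure $O(Q^{2d+1}N^{-s})$. By (a), $\Phi=|F|^{2s}$ outside $\mathfrak M$.

By (b) and (c), the tails of $\mathfrak S$ and $\mathfrak J$ beyond $Q$ are $O(Q^{-1/d})$. On each box, $e(-\mathbf h\cdot x)=e(-\mathbf h\cdot b/n)+O_{\mathbf h}(Q/N)$. For small $\beta$ it follows that
$$\int_{\mathfrak M}|F|^{2s}e(-\mathbf h\cdot x)\,dx=\mathfrak S(\mathbf h)\mathfrak JN^s+O_{\mathbf h}(N^sQ^{-1/d}),$$
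$$\int_{\mathfrak M}\Phi\le\lambda\int_{\mathfrak M}|F|^{2s-1}\lesssim N^{s-\beta}.$$
It remains to save a power of $N$ in the Fourier coefficient $\widehat\Phi(\mathbf h)$.

**Shifting.** We adapt the shifting argument of [BH, W3]. Let $Y=\lfloor N^{1/2}\rfloor$. For $1\le y\le Y$, the difference $\big||F\circ\mathsf T_y|-|F|\big|$ is bounded by the moduli of two Weyl sums of length $y$. Hölder's inequality and Vinogradov's mean value theorem give
$$\|\Phi\circ\mathsf T_y-\Phi\|_1\lesssim N^{s-1/4+\varepsilon}.$$
Change variables by $\mathsf T_y$ and average over $y$:
$$\widehat\Phi(\mathbf h)=\int\Phi\,W+O(N^{s-1/4+\varepsilon}),\qquad W(x)=\frac1Y\sum_{y=1}^Ye(-\mathbf h\cdot\mathsf T_yx).$$

Put $\theta=\beta/(6C)$. The set where $|W|\le N^{-\theta}$ contributes $O(N^{s-\theta+\varepsilon})$.

Let $l<d$ be the least index with $h_l\ne0$. The polynomial $y\mapsto\mathbf h\cdot\mathsf T_yx$ has coefficient $\binom dlh_lx_d$ at $y^{d-l}$. By (a), the set where $|W|>N^{-\theta}$ is covered by $O_{\mathbf h}(N^{3C\theta})$ slabs $\Omega$, in each of which $x_d$ ranges over an interval of length $N^{-1/2}$. On each slab, Theorem 4 gives
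$$\int_\Omega\Phi\le\lambda\int_\Omega|F|^{2s-1}\lesssim N^{s-\beta+\varepsilon}.$$
The slabs therefore contribute $O_{\mathbf h}(N^{s-\beta/2+\varepsilon})$ in total. ∎

## References

- [ACK] G. I. Arkhipov, V. N. Chubarikov, A. A. Karatsuba, *Trigonometric Sums in Number Theory and Analysis*, de Gruyter, 2004.
- [BD] J. Bourgain, C. Demeter, *Decouplings for surfaces in $\mathbb R^4$*, J. Funct. Anal. 270 (2016).
- [BDG] J. Bourgain, C. Demeter, L. Guth, *Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three*, Ann. of Math. 184 (2016).
- [BG] J. Bourgain, L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, Geom. Funct. Anal. 21 (2011).
- [BH] J. Brandes, K. Hughes, *On the inhomogeneous Vinogradov system*, Bull. Aust. Math. Soc. 106 (2022).
- [Bo] J. Bourgain, *Decoupling, exponential sums and the Riemann zeta function*, J. Amer. Math. Soc. 30 (2017).
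- [CS] C. Chen, I. E. Shparlinski, *Restricted mean value theorems and metric theory of restricted Weyl sums*, arXiv:1912.01307.
- [De] C. Demeter, *On $L^{12}$ square root cancellation for exponential sums associated with nondegenerate curves in $\mathbb R^4$*, Trans. Amer. Math. Soc. 375 (2022).
- [DGW] C. Demeter, L. Guth, H. Wang, *Small cap decouplings*, Geom. Funct. Anal. 30 (2020).
- [DL] C. Demeter, B. Langowski, *Restriction of exponential sums to hypersurfaces*, arXiv:2104.11367.
- [Dr] S. W. Drury, *Restrictions of Fourier transforms to curves*, Ann. Inst. Fourier 35 (1985).
- [FFGH] G. Fang, S. Fang, V. Z. Guo, D. He, *Local square-root cancellation for quartic Weyl sums*, arXiv:2611.39850.
- [GIOW] L. Guth, A. Iosevich, Y. Ou, H. Wang, *On Falconer's distance set problem in the plane*, Invent. Math. 219 (2020).
- [Gl] J. Glidewell, *A continuum of small-cap decouplings and exponential sums for the moment curve in $\mathbb R^4$*, arXiv:2605.27065.
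- [GLYZ] S. Guo, Z. K. Li, P.-L. Yung, P. Zorin-Kranich, *A short proof of $\ell^2$ decoupling for the moment curve*, Amer. J. Math. 143 (2021).
- [GM] L. Guth, D. Maldague, *Small cap decoupling for the moment curve in $\mathbb R^3$*, Anal. PDE 17 (2024).
- [GMW] L. Guth, D. Maldague, H. Wang, *Improved decoupling for the parabola*, J. Eur. Math. Soc. 26 (2024).
- [GT] B. Green, T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012).
- [JO] S. Jeong, C. Oh, *Amplitude dependent wave envelope type estimates for moment curves and applications*, arXiv:2611.26581.
- [PS] M. Pramanik, A. Seeger, *$L^p$ regularity of averages over curves and bounds for associated maximal operators*, Amer. J. Math. 129 (2007).
- [V] R. C. Vaughan, *The Hardy–Littlewood Method*, 2nd ed., Cambridge, 1997.
- [W1] T. D. Wooley, *Nested efficient congruencing and relatives of Vinogradov's mean value theorem*, Proc. London Math. Soc. 118 (2019).
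- [W2] T. D. Wooley, *Subconvexity in the inhomogeneous cubic Vinogradov system*, J. London Math. Soc. 107 (2023).
- [W3] T. D. Wooley, *Subconvexity in inhomogeneous Vinogradov systems*, Quart. J. Math. 74 (2023).
- [Y] Y. Yomdin, *The geometry of critical and near-critical values of differentiable mappings*, Math. Ann. 264 (1983).
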